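\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,parskip,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ga}{\gamma}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\sn}[1]{\|#1\|_\infty}

\title[Self-avoiding polygons and bridges]{Self-avoiding polygons and bridges:\\ power-law lower bounds via polygon splitting}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $p_n$, $b_n$ and $c_n$ count the self-avoiding polygons, bridges and walks of length $n$ in $\Z^d$, and let $\mu$ be the connective constant. In every dimension $d\ge2$, we show that each interval $[n/2,n]$ contains a length $m$ with $p_m\ge n^{-C}\mu^m$, and that $p_n\ge e^{-C(\log n)^2}\mu^n$ for all even $n\ge4$. The same holds for bridges. The classical lower bounds lose a stretched exponential factor. We also give a power-law lower bound on the critical weight of bridges with a prescribed endpoint, and prove that $c_n\le \exp(Cn^{1/d}\log n)\mu^n$, which improves Kesten's bound of 1964 in dimensions three and four. The main tool is a technique of \emph{polygon splitting}.
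\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The numbers of self-avoiding walks, bridges and polygons grow at a common exponential rate, and in each case the correction is predicted to be a power of the length. In low dimensions, the standard estimates on these corrections come from the unfolding argument of Hammersley and Welsh~\cite{HW}, which loses a stretched exponential factor. Here we remove this loss for polygons and bridges. Our general reference is~\cite{MS}.

\subsection{The model}

Fix $d\ge2$. A \emph{path} of length $n$ is a sequence $\ga=(\ga_0,\dots,\ga_n)$ in $\Z^d$ whose consecutive terms are nearest neighbours. We call it a \emph{walk} if its terms are distinct, so that all walks here are self-avoiding. The \emph{height} $h(x)$ of a point $x$ is its first coordinate. A walk of length $n\ge1$ is a \emph{bridge} if $h(\ga_0)<h(\ga_i)\le h(\ga_n)$ for $1\le i\le n$. A \emph{polygon} is a simple cycle in $\Z^d$, with no root or orientation; its length is even and at least four.

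Let $c_n$, $b_n$ and $p_n$ be the numbers of walks, bridges and polygons of length~$n$, up to translation, and set $\mu=\lim_n c_n^{1/n}$. The bounds $c_n\ge\mu^n$, $b_n\le\mu^n$ and $p_n\le(d-1)\mu^n$ follow from subadditivity. In the other direction, Hammersley and Welsh~\cite{HW} and Kesten~\cite{K63} showed that
\begin{equation}\label{e.classical}
c_n\le e^{Cn^{1/2}}\mu^n,\qquad b_n\ge e^{-Cn^{1/2}}\mu^n,\qquad p_n\ge e^{-Cn^{1/2}}\mu^n ,
\end{equation}
the last for even $n\ge4$. These estimates remain in routine use. Two of them, for example, enter Hammond's proof~\cite{Hsnake} that a uniform walk of length $n$ ends next to its starting point with probability at most $n^{-1/2+o(1)}$.

It is also known that $\sum_n b_n\mu^{-n}=\infty$. This yields power-law lower bounds on $b_n\mu^{-n}$ and $p_n\mu^{-n}$ along a subsequence, but one that might be extremely sparse. That limitation is the reason why the square lattice theorem of Duminil-Copin, Ganguly, Hammond and Manolescu~\cite{DGHM} is subsequential. Our principal result gives a power law on every scale, and a quasi-polynomial bound at every length.

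\begin{theorem}\label{t.main}
Let $d\ge2$. There is a constant $C=C(d)$ with the following properties.
\begin{enumerate}
\item For every $n\ge4$, there is an even $m\in[n/2,n]$ such that
$$p_m\ge n^{-C}\mu^m .$$
\item For every even $n\ge4$,
$$p_n\ge e^{-C(\log n)^2}\mu^n .$$
\end{enumerate}
Both statements also hold with bridges in place of polygons, the second for every $n\ge2$.
\end{theorem}

\subsection{Bridges with a prescribed endpoint}

When we specify the endpoint of a bridge rather than its length, we obtain a power law without exception.

\begin{theorem}\label{t.point}
Let $d\ge2$. There is a constant $C=C(d)$ such that, for every $L\ge1$ and every $x\in\Z^d$ with $h(x)=\sn{x}=L$,
$$\sum_{\beta}\mu^{-|\beta|}\ge(2L)^{-C} ,$$
where the sum is over bridges $\beta$ from $0$ to $x$ contained in $[-2L,2L]^d$, and $|\beta|$ denotes length.
\end{theorem}

The two-point function is $G_z(x)=\sum_\ga z^{|\ga|}$, summed over walks from $0$ to $x$. For $z<1/\mu$, the inverse correlation length is $\mathsf m(z)=\liminf_k -k^{-1}\log G_z(ke_1)$.

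\begin{corollary}\label{c.twopoint}
For $x\ne0$, we have $G_{1/\mu}(x)\ge(2\sn{x})^{-C}$. For $t\in(0,1/2]$,
$$\mathsf m\big(e^{-t}/\mu\big)\le C\,t^{1/d}\big(\log (1/t)\big)^{1-1/d} .$$
\end{corollary}

Thus the correlation length exponent, if it exists, is at least $1/d$.

\subsection{The number of walks}

Kesten~\cite{K64} proved in 1964 that $c_n\le\exp(Cn^{2/(d+2)}\log n)\mu^n$; see \cite[Section~3.3]{MS}. To our knowledge, the exponent $2/(d+2)$ has not since been lowered in dimension three or four. Theorem~\ref{t.point} allows us to lower it.

\begin{theorem}\label{t.walks}
Let $d\ge2$. There is a constant $C=C(d)$ such that, for $n\ge2$,
$$c_n\le\exp\big(Cn^{1/d}\log n\big)\,\mu^n .$$
\end{theorem}

When $d=2$, this gives nothing new. Hutchcroft~\cite{Hut} replaced $Cn^{1/2}$ by $o(n^{1/2})$ in the first bound of~\eqref{e.classical}, and a quantitative form appears in~\cite{APPP}. A smaller power of $n$ was obtained for $\Z^2$ along a subsequence in~\cite{DGHM}, and Lu~\cite{Lu} has recently obtained $o(n^{1/3})$ for $\Z^2$ at all lengths.

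\subsection{Conjectural exponents and remaining questions}

One expects that $p_n=n^{-\theta+o(1)}\mu^n$, with $\theta=5/2$ when $d=2$; see~\cite{Hsnake}. Polygon joining gives lower bounds on $\theta$: when $d=2$, Madras~\cite{Mad} proved that $p_n\le Cn^{-1/2}\mu^n$, and Hammond~\cite{Hjoin} that $p_n\le n^{-3/2+o(1)}\mu^n$ on a set of full density. Theorem~\ref{t.main}(1) is a bound in the opposite direction that holds on all scales, with no assumption that $\theta$ exists. Our constants could be made explicit, but would be far from the predicted values.

We do not prove a power-law lower bound on $p_n\mu^{-n}$ at each individual length. The extra logarithm in Theorem~\ref{t.main}(2) arises because we join about $\log n$ polygons to reach a given length exactly. Nor do we prove a power-law upper bound on $c_n\mu^{-n}$. The closing probability studied in~\cite{Hsnake} equals $2(n+1)p_{n+1}/c_n$ for odd $n\ge3$, and our results bound it below only by $\exp(-Cn^{1/d}\log n)$.

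\subsection{High dimensions and the hexagonal lattice}

For $d\ge5$, Hara and Slade~\cite{HS} showed by the lace expansion that $c_n\sim A\mu^n$, which is much stronger than Theorem~\ref{t.walks}. On the hexagonal lattice, the parafermionic observable yields power-law lower bounds for polygons on all scales~\cite{DGHM}, and the exact order of the critical weight of strip crossings has been announced in~\cite{OAI}. Our arguments use neither tool, and are the same in every dimension $d\ge2$.

\subsection{The method and its antecedents}

The proof of Theorem~\ref{t.main} has three steps.
\begin{enumerate}
\item We find many polygons on each scale of \emph{diameter}. If bridges were scarce on some scale, then every long bridge could be cut, by inserting smaller polygons, into pieces of very small total weight. This would force $\sum_nb_n\mu^{-n}<\infty$.
\item From these polygons we build walks that follow a prescribed route.
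\item We pass from diameter to \emph{length}. A winding argument shows that every polygon has two vertices, far apart along it, that can be linked by such walks through its complement. The polygon can then be split into two shorter ones, and we iterate.
\end{enumerate}

Several ingredients come from earlier work. Sliding a polygon into contact with another set is the basis of Madras' join~\cite{Mad}. Polygons were inserted into the branches of a walk, for a different purpose, in~\cite{DGHM}. Lemma~\ref{l.close} is the classical construction of a polygon from two bridges \cite[Theorem~3.2.4]{MS}. Lemma~\ref{l.chain} is a discrete form of the decomposition of Neveu and Pitman~\cite{NP}, and is related to the unfoldings in~\cite{HW,DH}. Lemma~\ref{l.winding} is a discrete form of the fact that a disc does not retract onto its boundary.

\subsection{Structure of the paper}

Section~\ref{s.general} contains notation and classical facts. The three steps occupy Sections~\ref{s.diam}, \ref{s.steer} and~\ref{s.split}. Theorem~\ref{t.point} and its corollary are proved in Section~\ref{s.steer}, and Theorem~\ref{t.walks} in Section~\ref{s.walks}.

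\section{Some preliminaries}\label{s.general}

\subsection{Notation}

\subsubsection{Constants and distances}
The letters $C$ and $c$ denote positive constants that depend only on $d$ and may change from line to line. We write $e_1,\dots,e_d$ for the standard basis, call $\pm e_i$ a \emph{direction}, and set $\N=\{0,1,\dots\}$. Distances are measured in $\sn{\cdot}$ unless we call them Euclidean, in which case the norm is written $\|\cdot\|$.

The \emph{$j$-extent} of a finite set is the difference between the largest and smallest values of the $j$th coordinate on it. The diameter is the largest of the $d$ extents. A path is \emph{monotone} if each coordinate is monotone along it.

\subsubsection{Weak bridges}
We write $\ga_{[a,b]}=(\ga_a,\dots,\ga_b)$. A walk of length $n$ is a \emph{weak bridge} if $h(\ga_0)\le h(\ga_i)\le h(\ga_n)$ for all $i$, and its height is then $h(\ga_n)-h(\ga_0)$. Adding an initial step in direction $e_1$ turns a weak bridge into a bridge.

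\subsubsection{Weights}
The \emph{weight} of a family $\mathcal F$ of paths or polygons, counted up to translation, is
$$w(\mathcal F)=\sum_{\ga\in\mathcal F}\mu^{-|\ga|} .$$
A walk or polygon of diameter at most $R$ has length at most $(R+1)^d$. From a family of such objects we may therefore extract a subfamily on which length, extents and (for walks) displacement are constant, while retaining a fraction $(2R)^{-C}$ of the weight.

\subsubsection{Sliding}
Let $Q$ and $S$ be disjoint finite sets and let $e$ be a direction such that $Q+te$ meets $S$ for some $t\in\N$. To \emph{slide} $Q$ in direction $e$ is to replace it by $Q+(t-1)e$ for the least such $t$. After sliding, $Q$ is still disjoint from $S$, and some $q\in Q$ satisfies $q+e\in S$.

\subsection{Classical facts about bridges and polygons}

\begin{lemma}\label{l.classic}
\leavevmode
\begin{enumerate}
\item $b_{m+n}\ge b_mb_n$ and $b_n\le\mu^n$ for $m,n\ge1$.
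\item $\sum_{n}b_n\mu^{-n}=\infty$.
\item $p_{m+n}\ge p_mp_n/(d-1)$ and $p_n\le(d-1)\mu^n$ for even $m,n\ge4$.
\end{enumerate}
\end{lemma}
\noindent{\bf Proof.} See \cite[Section~1.2]{MS} for (1), \cite[Corollary~3.1.8]{MS} for (2), and \cite[Theorem~3.2.3]{MS} and the discussion following it for (3). \qed

\begin{lemma}\label{l.close}
Let $R\ge2$ and let $\cB$ be a family of bridges of height at least $H$ and diameter in $[D,R]$. Then the polygons with $1$-extent at least $H$ and diameter in $[D/2,5R]$ have weight at least $R^{-C}w(\cB)^2$.
\end{lemma}
\noindent{\bf Proof.} We may assume that all members of $\cB$ run from $0$ to the same point $x$ and have the same length $m$. Choose a nonzero $u\in\R^d$ orthogonal to $x$, and a direction $e$ with $\langle u,e\rangle>0$.

Take $\beta,\beta'\in\cB$, and let $i$ maximize $\langle u,\beta_i\rangle$. Concatenate $\beta$ with itself, keep the part between times $i$ and $i+m$, and translate it to start at $0$. The result $\tilde\beta$ is a walk from $0$ to $x$ in $\{\langle u,\cdot\rangle\le0\}$. Using a minimizing index $i'$, we likewise obtain from $\beta'$ a walk $\tilde\beta'$ from $0$ to $x$ in $\{\langle u,\cdot\rangle\ge0\}$. The walks $\tilde\beta$ and $\tilde\beta'+e$ are disjoint. With the edges $\{0,e\}$ and $\{x,x+e\}$, they form a polygon of length $2m+2$.

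This polygon contains $0$ and $x$, so its $1$-extent is at least $H$. Each of $\beta$ and $\tilde\beta$ is a concatenation of two subwalks of the other, so their diameters differ by a factor of at most two; the same is true of $\beta'$ and $\tilde\beta'$. The polygon's diameter thus lies in $[D/2,4R+1]$. Finally, $(\beta,\beta')$ is determined by the polygon, a root, an orientation and $(i,i')$, so the map is at most $R^C$-to-one. \qed

\section{Polygons on every scale of diameter, via insertion}\label{s.diam}

\begin{proposition}\label{p.diam}
There are constants $K\in\N$ and $C$ such that, for every integer $L\ge1$, the polygons of diameter in $[L,KL]$ have weight at least $(2L)^{-C}$.
\end{proposition}

We deduce this from its counterpart for weak bridges.

\begin{proposition}\label{p.nogap}
There is an integer $J\ge12$ such that, for every integer $L>\mu$, the weak bridges of diameter in $[L,(4J+62)L]$ have weight greater than $L^{-J}$.
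\end{proposition}

\noindent{\bf Proof of Proposition~\ref{p.diam}.} For $L\le\mu$, a single square of side $L$ suffices. Otherwise apply Proposition~\ref{p.nogap} with $2L$ in place of $L$, add an initial step to each weak bridge, and use Lemma~\ref{l.close}. \qed

\subsection{Chains of tall bridges}

We first identify walks that can be decomposed into weak bridges with no piece of small height.

\begin{lemma}\label{l.chain}
Let $r\ge1$ be an integer and $\ga$ a walk of length $n$. Suppose that each of $\ga$ and its reversal has an initial segment of $1$-extent at least $r$ whose first vertex is a lowest or a highest vertex of that segment. Then $\ga$ is a concatenation of walks that are alternately weak bridges and reflections of weak bridges in a horizontal hyperplane, each of height at least $r$.
\end{lemma}
\noindent{\bf Proof.} Write $h_t=h(\ga_t)$. Call a time $s$ a \emph{trough} if, after $s$, the walk reaches height $h_s+r$ without first going below $h_s$. Define a \emph{peak} symmetrically. By hypothesis, time $0$ is a trough or a peak. We show how to cut off the piece that begins at a trough $s$; peaks are treated in the same way.

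Let $\tau$ be the first time after $s$ for which $h_\tau=\max_{s\le t\le\tau}h_t-r$, with $\tau=\infty$ if there is none. From $s$ until it first reaches $h_s+r$, the height lies in $[h_s,h_s+r-1]$, so $\tau$ comes later. From then until just before $\tau$, the height exceeds its running maximum minus $r$, and hence exceeds $h_s$.

If $\tau<\infty$, let $t$ be a time of maximal height in $[s,\tau]$. Then $\ga_{[s,t]}$ is a weak bridge of height at least $r$, and $t$ is a peak. We continue from $t$.

If $\tau=\infty$, let $u$ be the last time at which $|h_u-h_n|=r$. By the hypothesis on the reversal, $u$ exists, and the heights after time $u$ lie between $h_n$ and $h_u$ and differ from $h_u$. They therefore have range less than $r$, which shows that $u\ge s$. Since the height never falls by $r$ after time $s$, we have $h_u=h_n-r$, and $h_t<h_u+r=h_n$ for $t\in[s,u]$. So $\ga_{[s,n]}$ is a weak bridge of height at least $r$, and it is the last piece. \qed

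\subsection{A scale without bridges makes the bridge series converge}

\noindent{\bf Proof of Proposition~\ref{p.nogap}.} Let $J\ge12$, to be fixed at the end; no constant below depends on $J$. Set $K_0=4J+62$. Suppose that, for some $L>\mu$,
\begin{equation}\label{e.gap}
\text{the weak bridges of diameter in $[L,K_0L]$ have weight at most $L^{-J}$.}
\end{equation}

{\em Step 1: the polygons to be inserted.} Let $\cB_r$ be the family of weak bridges of height at least $r$ and diameter at most $K_0L$. Fix the least integer $r\ge1$ such that
\begin{equation}\label{e.r}
w(\cB_r)\le1/L .
\end{equation}
We have $r\le L$ by~\eqref{e.gap}, and $r\ge2$ because a single step has weight $1/\mu$. By the minimality of $r$ and~\eqref{e.gap}, the weak bridges of height at least $r-1$ and diameter less than $L$ have weight at least $1/(2L)$. Add an initial step to each and concatenate them in pairs. The resulting bridges have height at least $2r$, diameter at most $2L$ and weight at least $L^{-C}$. Lemma~\ref{l.close} now provides a family $\cQ$ of polygons with
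\begin{equation}\label{e.Q}
\text{$1$-extent at least $2r$,}\qquad\text{diameter at most $10L$,}\qquad w(\cQ)\ge L^{-C}.
\end{equation}

{\em Step 2: dressed walks.} A \emph{handle} is a walk of diameter at most $11L$ and $1$-extent at least $r$ whose first vertex is one of its lowest or highest vertices. A \emph{dressed walk} is a triple $(\ga,a,b)$, where $\ga$ is a walk and $0\le a<b\le|\ga|$, such that
\begin{itemize}
\item $\ga_{[0,a]}$ and the reversal of $\ga_{[b,|\ga|]}$ are handles;
\item the \emph{core} $\ga_{[a,b]}$ has diameter at least $JL$.
\end{itemize}
It has weight $\mu^{-|\ga|}$. Call it \emph{small} if its core has diameter less than $4(J+10)L$. Let $T_m<\infty$ be the total weight of dressed walks whose core has length $m$, and let $S_m$ be the contribution of the small ones.

All but finitely many bridges have diameter at least $JL$. Each such bridge becomes a dressed walk when $r$ steps in direction $e_1$ are added at either end. By Lemma~\ref{l.classic}(2),
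\begin{equation}\label{e.Tinf}
\sum_mT_m=\infty .
\end{equation}

{\em Step 3: small dressed walks are scarce.} If $(\ga,a,b)$ is small, then $\ga$ has diameter in $[JL,K_0L]$. By Lemma~\ref{l.chain}, $\ga$ is determined by a sign and a list of $k\ge1$ members of $\cB_r$. Either some member has diameter at least $L$, or $k\ge J$. Given $\ga$, there are at most $L^C$ choices of $(a,b)$, because a handle has length at most $(11L+1)^d$. From~\eqref{e.gap} and~\eqref{e.r}, we obtain
\begin{equation}\label{e.S}
S:=\sum_mS_m\le 2L^{C}\Big(\sum_{k\ge1}kL^{-(k-1)}L^{-J}+\sum_{k\ge J}L^{-k}\Big)\le 12L^{C-J}.
\end{equation}

{\em Step 4: the other dressed walks can be cut in two.} Let $(\ga,a,b)$ be a dressed walk that is not small, and let $Q\in\cQ$. For some $j$, the core has $j$-extent at least $4(J+10)L$. It thus has a vertex $v$ whose $j$th coordinate differs by at least $(J+10)L$ from those of both $\ga_a$ and $\ga_b$.

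Choose $i\ne j$. Place $Q$ far from $\ga$, with a vertex on the ray $v+\N e_i$, and slide it towards $\ga$ in direction $-e_i$. Then $Q$ is disjoint from $\ga$, and $q-e_i=\ga_t$ for some $q\in Q$ and some $t$. The $j$th coordinate of $\ga_t$ is within $10L$ of that of $v$, so it differs by at least $JL>11L$ from those of $\ga_a$ and $\ga_b$. Hence $\ga_t$ lies on neither handle, and both $\ga_{[a,t]}$ and $\ga_{[t,b]}$ have diameter at least $JL$.

By~\eqref{e.Q}, $Q$ has a lowest or highest vertex $o$ with $|h(o)-h(q)|\ge r$. Each of the two arcs of $Q$ from $o$ to $q$, followed by the step to $\ga_t$, is a handle. Attach the reversal of one to the end of $\ga_{[0,t]}$, and attach the other to the start of $\ga_{[t,|\ga|]}$. We obtain two dressed walks, with cores $\ga_{[a,t]}$ and $\ga_{[t,b]}$ and total length $|\ga|+|Q|+2$. They determine $(\ga,a,b)$ and $Q$: one translates them so that the end of the first core is the start of the second. Therefore
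\begin{equation}\label{e.rec}
T_m\le S_m+\lambda\sum_{l=1}^{m-1}T_lT_{m-l},\qquad\text{where }\lambda=\mu^2/w(\cQ)\le L^{C}.
\end{equation}

{\em Step 5: conclusion.} Since $L\ge2$, the bounds~\eqref{e.S} and~\eqref{e.rec} allow us to fix $J=J(d)$ so that $4\lambda S\le1$. The partial sums $U_k=\sum_{m\le k}T_m$ satisfy $U_0=0$ and $U_k\le S+\lambda U_{k-1}^2$. By induction, $U_k\le2S$ for all $k$. This contradicts~\eqref{e.Tinf}. \qed

\section{Steering walks along a given path}\label{s.steer}

\subsection{The apparatus}

\subsubsection{A stock of polygons}
By Proposition~\ref{p.diam} and lattice symmetry, we may fix for each integer $L\ge1$ a family $\cQ_L$ of polygons, with $w(\cQ_L)\ge(2L)^{-C}$, whose members have
\begin{itemize}
\item a common diameter $D(L)\in[L,KL]$, equal to their $1$-extent;
\item a common length $\ell(L)$, which necessarily lies in $[2L,(KL+1)^d]$.
\end{itemize}
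We know nothing more about $\ell$. For use in Section~\ref{s.split}, we will record the lengths of the walks that we build in terms of
$$\ell^*(s)=\max\{\ell(L):1\le L\le s\},\qquad s\ge1 .$$

\subsubsection{Cost}
\begin{definition}
A family of walks has \emph{cost $k$ at scale $s$} if its weight is at least $(2s)^{-k}$ and each member has length at most $k\,\ell^*(s)$.
\end{definition}

This property persists when $k$ or $s$ is increased. We will use two further observations.

First, \emph{costs add under concatenation}. That is, suppose given families of walks from $x_0$ to $x_1$, from $x_1$ to $x_2$, and so on, all of whose concatenations are self-avoiding. A concatenation determines its pieces, so the sum of the costs at scale $s$ is a cost for the concatenated family.

Second, \emph{polygons supply arcs}. Suppose that each $Q\in\cQ_L$ is moved by a lattice automorphism, which may depend on $Q$, and is then marked at an ordered pair of distinct vertices. Suppose also that at most $(2L)^C$ pairs occur. Then, for some pair $(a,b)$, the arcs from $a$ to $b$ of the polygons marked at $(a,b)$ form a family $\cA$ of bounded cost at scale $L$. Indeed, a polygon is determined by its two arcs, so that the best pair gives $w(\cA)^2\ge(2^dd!)^{-1}(2L)^{-C}w(\cQ_L)$.

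\subsubsection{The steering tool}
\begin{proposition}\label{p.steer}
Let $s\ge1$ be an integer, and let $\pi$ be a path from $b$ to $b'$, where $\sn{b-b'}\ge200s$. Suppose that $\pi$ begins with $100s$ steps in a direction $e$ and thereafter stays at distance at least $100s$ from $b$. Suppose that the reversal of $\pi$ has the same property with respect to $b'$ and a direction $e'$. Then there is a family of walks from $b$ to $b'$, of cost $C|\pi|/s$ at scale $2s$, each of whose members has these properties:
\begin{enumerate}
\item it lies within distance $15s$ of $\pi$;
\item each of its vertices $x\ne b$ within distance $15s$ of the ray $b+\N e$ satisfies $\langle x-b,e\rangle>0$, and likewise for $b'$ and $e'$.
\end{enumerate}
\end{proposition}

\noindent{\bf Proof of Theorem~\ref{t.point}.} If $L<200$, use one monotone bridge. Otherwise set $s=\lfloor L/200\rfloor$, and let $\pi$ be a monotone path from $0$ to $x$ that begins and ends with $100s$ steps in direction $e_1$. Proposition~\ref{p.steer} gives a family of walks in $[-2L,2L]^d$ of weight at least $(2L)^{-C}$. By property~(1), a vertex of height at most $0$ on such a walk is within $15s$ of the initial vertical segment of $\pi$. By property~(2), it is the origin. Similarly, the only vertex of height at least $L$ is $x$. So the walks are bridges. \qed

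\medskip

\noindent{\bf Proof of Corollary~\ref{c.twopoint}.} The first bound follows by lattice symmetry. The bridges from $0$ to $Le_1$ in Theorem~\ref{t.point} have length at most $(5L)^d$. Concatenating $k$ of them, we find for $z=e^{-t}/\mu$ that
$$G_z(kLe_1)\ge\big((2L)^{-C}e^{-t(5L)^d}\big)^k .$$
Thus $\mathsf m(z)\le CL^{-1}\big(\log(2L)+tL^d\big)$. Take $L=\lceil(t^{-1}\log(1/t))^{1/d}\rceil$. \qed

\subsection{Rods and elbows}

The walks in Proposition~\ref{p.steer} are assembled from two kinds of piece.

\begin{lemma}[Rods]\label{l.rod}
For integers $H\ge s\ge1$, there is a family of bridges from $0$ to $He_1$, contained in $[0,H]\times[-s,s]^{d-1}$, of cost $CH/s$ at scale $s$.
\end{lemma}
\noindent{\bf Proof.} If $s<6K$, use the straight line. Otherwise let $L=\lfloor s/(6K)\rfloor$ and $D=D(L)$, so that $cs\le D\le s/6$.

Fix an integer $k\in[D,2D]$. Given $Q,Q'\in\cQ_L$, place $Q$ at heights $[0,D]$ and $Q'$ at heights $[k-D,k]$. Each has a vertex of height $D$. Put these two vertices far apart on a line parallel to $e_2$, and slide $Q'$ along this line towards $Q$. The polygons are then disjoint and have adjacent vertices $q\in Q$ and $q'\in Q'$.

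At least one of the two edges at a lowest vertex of a polygon is horizontal, so a polygon has at least two lowest vertices, and likewise two highest. Choose a lowest vertex $a\ne q$ of $Q$ and a highest vertex $b\ne q'$ of $Q'$. The arcs from $a$ to $q$ and from $q'$ to $b$, together with the edge $\{q,q'\}$ used twice, make two weak bridges from $a$ to $b$. These have height $k$, diameter at most $2D+1$ and total length $2\ell(L)+2$. With the location of the edge $\{q,q'\}$, they determine $(Q,Q')$. The square of the weight of all weak bridges so formed is thus at least $(2L)^{-C}w(\cQ_L)^2$.

Pass to a subfamily with a common displacement, and add an initial step. Concatenate this family with its image under the map that negates coordinates $2,\dots,d$. We obtain bridges from $0$ to $(2k+2)e_1$, of cost $C$ at scale $s$, whose other coordinates are at most $4D+2\le s$ in absolute value. One more step gives bridges to $(2k+3)e_1$. This treats every height in $[2D+2,4D+3]$. Any $H\ge s$ is a sum of at most $H/(2D+2)$ integers from this interval, and concatenation completes the proof. \qed

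\begin{lemma}[Elbows]\label{l.elbow}
For an integer $s\ge1$, there is a family of walks from $-se_1$ to $se_2$, with all other vertices in $(-s,s)^d$, of cost $C$ at scale $s$.
\end{lemma}
\noindent{\bf Proof.} If $s<8K$, use the two straight segments that meet at the origin. Otherwise let $L=\lfloor s/(8K)\rfloor$ and $D=D(L)$, so that $cs\le D\le s/8$. Write $f(x)=x_1+x_2$.

Translate each $Q\in\cQ_L$ so that $0$ is a lowest vertex. After negating the second coordinate if necessary, some highest vertex has $f\ge D$. Mark $Q$ at $0$ and at a vertex that maximizes $f$. This supplies a point $v$ with $D\le f(v)\le2D$ and a family of arcs from $0$ to $v$, of cost $C$ at scale $s$, that lie in $\{x_1\ge0,\ f\le f(v)\}$ and have diameter at most $D$.

Starting at $-se_1$, follow a rod with parameter $D$ to $-(f(v)+2)e_1$; its height lies in $[D,s]$. Then take a step $e_1$, one of the arcs, and another step $e_1$. The rod and the arc occupy disjoint sets of heights. We have $f\le-f(v)-2+D\le-2$ on the rod and $f\le-1$ on the arc. The result is therefore a walk, on which $f<0$ except at the final vertex. That vertex is a fixed point of $\{f=0\}$. All vertices but the first lie in $(-s,s)^d$, because $3D+2<s$.

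The reflection that sends $(x_1,x_2)$ to $(-x_2,-x_1)$ fixes $\{f=0\}$ pointwise, negates $f$ and maps $-se_1$ to $se_2$. Concatenate the family just built with the reversal of its reflection. \qed

\subsection{Assembling the pieces}

\noindent{\bf Proof of Proposition~\ref{p.steer}.} We first replace $\pi$ by a path with well separated straight segments. Regard $5s\Z^d$ as a grid, with edges of length $5s$. Let $\pi^\circ$ be $\pi$ without its first and last $100s$ steps, and let $V$ be the set of grid points within distance $10s$ of $\pi^\circ$. The grid points within $10s$ of a given vertex form a box, and the boxes of adjacent vertices overlap, so $V$ is connected in the grid. It has at most $C|\pi|/s$ points, all at distance at least $90s$ from $b$ and $b'$.

From $b$, move in direction $e$, and then along each of the other $d-1$ axes in turn. Give each move a length in $[5s,10s)$, chosen so that we arrive at a grid point. Continue in direction $e$ until $V$ is first reached, which happens within distance $95s$ of $b$. Do the same from $b'$, and join the two points reached by a self-avoiding grid path in $V$.

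The resulting path $\hat\pi$ has length at most $C|\pi|$ and lies within $13s$ of $\pi$. Its maximal straight segments have length at least $5s$, and consecutive ones are perpendicular. We claim that nonconsecutive segments are at distance at least $5s$. For two segments of the grid part, this holds because they are disjoint unions of grid edges. The first $d+1$ segments form a monotone path, so any two of them that are not consecutive are separated by the length of a segment between them. The first $d$ segments lie within $10s$ of $b$, while those after the $(d+1)$st are at distance at least $85s$ from $b$. The same applies at $b'$, and the claim follows.

At each corner of $\hat\pi$, replace the $2s$ steps on either side by a suitably placed copy of an elbow with parameter $2s$. Replace what remains of each segment, which has length at least $s$, by a copy of a rod with parameter $s$. Orient the first rod away from $b$ and the last rod away from $b'$.

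A rod meets an adjacent elbow only at their common endpoint. The two rods adjacent to one corner are disjoint: in the coordinates of Lemma~\ref{l.elbow}, one has $|x_2|\le s$ and the other $x_2\ge2s$. Any other two pieces lie within $2s$ of two subsets of $\hat\pi$ that are at least $5s$ apart. So every concatenation is self-avoiding, and the costs sum to at most $C|\pi|/s$. Property~(1) is clear.

For property~(2), suppose that $x$ is within $15s$ of $b+\N e$ and that $\langle x-b,e\rangle\le0$. Then $\sn{x-b}\le30s$, so $x$ belongs to a piece that comes from the first $d+1$ segments. All such pieces other than the first rod lie in $\{\langle\cdot-b,e\rangle\ge3s\}$. The first rod is a bridge in direction $e$, so $x=b$. \qed

\section{Polygons on every scale of length, via splitting}\label{s.split}

Proposition~\ref{p.diam} leaves open the possibility that $\ell(L)$ jumps by a power of $L$ when $L$ increases by one. We fill such gaps with the next result. For a polygon $P$, let $\Lambda(P)$ be the smallest box in $\Z^d$, with sides parallel to the axes, that contains $P$. A \emph{link} of $P$ is a walk between two distinct vertices of $P$ that has no other vertex in $P$.

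\begin{proposition}[Polygon splitting]\label{p.split}
There are constants $\eps_0\in(0,1)$ and $C_1$ such that the following holds. Let $\eps\in(0,\eps_0]$, let $P$ be a polygon of diameter at most $R$, and let $r\ge\max\{1,d\eps R\}$. Then there are two vertices that divide $P$ into arcs of length at least $|P|/8$, and a family of links between them, of cost $C_1/\eps$ at scale $r$, that lie within distance $C_1\eps R$ of $\Lambda(P)$.
\end{proposition}

\subsection{Iterated splitting}

We will split a long polygon repeatedly, keeping each time the heavier of the two families produced. This halves the loss incurred in earlier steps. The early links can therefore be very thin and costly, and this stops the diameter from growing.

\begin{proposition}\label{p.window}
There are constants $M$ and $C$ such that, for every $n\ge\ell(1)$, some $m\in[n,Mn]$ satisfies $p_m\ge n^{-C}\mu^m$.
\end{proposition}
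\noindent{\bf Proof.} Let $r$ be the largest integer with $\ell^*(r)\le n$. Then $2\le 2r\le n$ and $\ell(r+1)>n$. We construct families $\cP_0,\cP_1,\dots$ of polygons, where the members of $\cP_j$ have a common length $m_j$ and diameter at most $R_j$. Write $w(\cP_j)=n^{-a_j}$. We begin with $\cP_0=\cQ_{r+1}$ and $R_0=2Kr$, so that $n<m_0\le n^C$ and $a_0\le C$.

Let $M\ge16$ be a large constant. We stop at the first $j$ with $m_j\le Mn$. Suppose that $m_j>Mn$ and that $R_j\le2R_0$, and set
$$\eps_j=(n/m_j)^{1/4}\le M^{-1/4} .$$
For $M$ large, $\eps_j\le\eps_0$ and $d\eps_jR_j\le r$, so Proposition~\ref{p.split} applies to each $P\in\cP_j$. The links that it provides have weight at least $n^{-C_1/\eps_j}$. Each has length at most
$$C_1n/\eps_j=C_1\eps_j^3m_j\le m_j/16 ,$$
again for $M$ large. Choose an ordered pair of these links, and close up the two arcs of $P$ with one link each. We obtain two polygons with lengths in $[m_j/8,15m_j/16]$ and diameters at most
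$$R_{j+1}:=(1+2C_1\eps_j)R_j .$$
Their lengths sum to those of $P$ and the two links. Moreover, $P$ and the links are determined by the two polygons and an oriented arc in each, for which there are at most $4m_j^4$ choices. The family $\cP'$ of all polygons so formed thus satisfies
$$w(\cP')^2\ge(4m_j^4)^{-1}\,n^{-2C_1/\eps_j}\,w(\cP_j) .$$
Let $\cP_{j+1}$ be the heaviest subfamily of $\cP'$ with a common length. Since $m_j\le m_0\le n^C$,
\begin{equation}\label{e.halve}
a_{j+1}\le a_j/2+C/\eps_j .
\end{equation}
For $i\le j$, we have $\eps_i\le(15/16)^{(j-i)/4}\eps_j$. Hence $R_{j+1}\le R_0\exp(CM^{-1/4})\le2R_0$ for $M$ large, and the construction may continue.

The lengths decrease, so we stop at some index $k$. Then $n<m_k\le Mn$, because either $k=0$ or $m_k\ge m_{k-1}/8>Mn/8$. For $j<k$, we have $m_j\le8^{k-j}Mn$, and so $1/\eps_j\le M^{1/4}2^{3(k-j)/4}$. Iterating~\eqref{e.halve} gives
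$$a_k\le2^{-k}a_0+CM^{1/4}\sum_{j<k}2^{-(k-j)}\,2^{3(k-j)/4}\le C' .$$
Take $m=m_k$. \qed

\medskip

\noindent{\bf Proof of Theorem~\ref{t.main}: (1).} By adjusting $C$, we may suppose $n$ large. Proposition~\ref{p.window}, applied to $\lfloor n/M\rfloor$, gives $m'\in[n/(2M),n]$ with $p_{m'}\ge n^{-C}\mu^{m'}$. Let $k=\lfloor n/m'\rfloor\le2M$. Then $m=km'$ lies in $[n/2,n]$, and $p_m\ge(d-1)^{-k}p_{m'}^k$ by Lemma~\ref{l.classic}(3).

{\bf (2).} By Lemma~\ref{l.classic}(3), the function $\phi(n)=\log\big((d-1)\mu^n/p_n\big)$ is subadditive on the even integers $n\ge4$. For even $n\ge8$, part (1) applied to $n-4$ gives an even $m$ with $\phi(m)\le C\log n$ and $4\le n-m\le3n/4$. Thus $\phi(n)\le C\log n+\phi(n-m)$. After at most $C\log n$ repetitions the argument of $\phi$ is less than $8$, so $\phi(n)\le C(\log n)^2$.

{\bf Bridges.} Cut a polygon of length $m$ at two distinct vertices, one lowest and one highest. Add an initial step to each of the two weak bridges obtained, and concatenate them. This map is at most $m$-to-one, so $b_{m+2}\ge p_m/m$. Since also $b_{n+1}\ge b_n$, both statements pass to bridges. \qed

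\medskip

We now turn to Proposition~\ref{p.split}. We will assign to each point of $\Lambda(P)$ a vertex of $P$ that can be reached from it cheaply. For a topological reason, some two neighbouring points must be assigned vertices that are far apart along $P$. For the rest of the section, $P$ is fixed, $\Lambda=\Lambda(P)$, and $\delta(x)$ denotes the Euclidean distance from $x$ to the vertex set of $P$.

\subsection{A winding argument}

Let $d_P$ denote graph distance along $P$.

\begin{lemma}\label{l.winding}
Let $\tau$ map $\Lambda$ to the vertex set of $P$, with $\tau(x)=x$ for $x\in P$. Then there are neighbours $x,x'\in\Lambda$ with $d_P(\tau(x),\tau(x'))\ge|P|/4$.
\end{lemma}
\noindent{\bf Proof.} Identify the vertices of $P$, in order, with $\Z/m\Z$, where $m=|P|$. If the conclusion fails, then $\tau(x')-\tau(x)$ has a representative $\Delta(x,x')\in(-m/4,m/4)$ for each pair of neighbours, and $\Delta$ is antisymmetric. The sum of $\Delta$ around a unit square is a multiple of $m$ of absolute value less than $m$, so it vanishes. Every cycle in a box is an integer combination of unit squares of that box. The sum of $\Delta$ around $P$ therefore vanishes too. But each of its $m$ terms equals one. \qed

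\subsection{Landing on the polygon}

We do not know how to steer walks to a prescribed vertex of $P$ at bounded cost. Instead we slide a small polygon onto $P$ and accept whichever vertex it touches. Set $\kappa=1/(12d^3)$.

\begin{lemma}\label{l.land}
Let $y\in\Z^d$ be such that $\rho=\delta(y)$ exceeds a suitable constant. Then there are a vertex $u\in P$, a point $b$, a direction $e$, a family $\cA$ of walks from $u$ to $b$, and a path $\sigma$ from $b$ to $y$, with the following properties.
\begin{enumerate}
\item $\cA$ has cost $C$ at scale $\rho$. Its members meet $P$ only at $u$, and each of their vertices $x$ satisfies $\langle x-b,e\rangle\le0$, $\delta(x)\le\kappa\rho$ and $\|x-y\|\le2\rho$.
\item $\sigma$ has length at most $C\rho$, and each of its vertices $x$ satisfies $\delta(x)\ge c\rho$ and $\|x-y\|\le\rho$. It consists of a straight segment in direction $e$ followed by a path on which $\delta\ge3\kappa\rho$.
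\end{enumerate}
\end{lemma}

For each such $y$, we fix these objects and call $u=u(y)$ the \emph{landing vertex} of $y$.

\medskip

\noindent{\bf Proof.} After a lattice automorphism, we may suppose that $0$ is a vertex of $P$ with $\|y\|=\rho$, and that $y_1\ge y_j\ge0$ for all $j$. Thus $y_1\ge\rho/\sqrt d$. We take $e=e_1$. Let $H=\lfloor\rho/d^2\rfloor\ge\rho/(2d^2)$ and
$$W=\{v\in\Z^d:\ 0\le v_j\le v_1\le H\text{ for all }j\}.$$
For $v\in W$, we have $\|y-v\|^2\le\rho^2-2v_1\rho/\sqrt d+dv_1^2\le\rho^2-v_1\rho/d$. Hence
\begin{equation}\label{e.cone}
\delta(v)\ge\rho-\|y-v\|\ge v_1/(2d),\qquad v\in W .
\end{equation}
Let $L=\lfloor\kappa\rho/(4d^2K)\rfloor$ and $D=D(L)$, so that $D\ge c\rho$ and $4d^2D\le\kappa\rho\le H$.

Given $Q\in\cQ_L$, choose a lowest vertex $a$ and a highest vertex $b$. Negate some of the coordinates $2,\dots,d$ so that $b-a$ has no negative coordinate, and place $a$ at $3d^2De_1$. By~\eqref{e.cone}, $\delta(a)>dD$, so $Q$ is disjoint from $P$. Slide $Q$ in direction $-e_1$. Since $0\in P$, it stops with $a=te_1$ for some $t\in[1,3d^2D]$. There is then a vertex $q\in Q$ with $u:=q-e_1\in P$.

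Now $b\in W$ and $b_1\ge D$, so $\delta(b)\ge D/(2d)>1$. In particular, $b\ne q$. Also $Q\cup\{u\}$ lies within Euclidean distance $3d^2D+dD+1\le\kappa\rho$ of the origin, and none of its points is higher than $b$. Mark $Q$ at $(q,b)$. For some value of this pair, the arcs from $q$ to $b$ form a family of cost $C$ at scale $L$. Adding the initial step from $u$ to $q$ gives $\cA$, and~(1) holds.

Let $\sigma$ run from $b$ in direction $e_1$ up to height $H$, and then monotonically to $y$. The straight part lies in $W$, so~\eqref{e.cone} gives $\rho-\|y-x\|\ge D/(2d)$ along it. At its end, $\rho-\|y-x\|\ge H/(2d)\ge3\kappa\rho$. This inequality persists along the monotone part, and~(2) follows. \qed

\begin{lemma}\label{l.link}
Let $\rho$ exceed a suitable constant. Let $\zeta$ be a path from $y$ to $y'$ on which $\delta\ge0.9\rho$. Suppose that $\delta(y),\delta(y')\le\rho$ and that $\sn{y-y'}\ge10\rho$. Then there is a family of links from $u(y)$ to $u(y')$, of cost $C|\zeta|/\rho$ at scale $\rho$, that lie within distance $3\rho$ of $\zeta$.
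\end{lemma}
\noindent{\bf Proof.} We use primes for the objects that Lemma~\ref{l.land} attaches to $y'$. The walks of $\cA$ and the path $\sigma$ are at distance at least $6\rho$ from the walks of $\cA'$ and the path $\sigma'$.

Let $\pi$ be the concatenation of $\sigma$, $\zeta$ and the reversal of $\sigma'$. It has length at most $C|\zeta|$, and $\delta\ge c\rho$ along it. It consists of a straight segment leaving $b$, a middle part on which $\delta\ge2\kappa\rho$, and a straight segment arriving at $b'$. Since $\delta(b),\delta(b')\le\kappa\rho$, the middle part is at Euclidean distance at least $\kappa\rho$ from $b$ and $b'$.

Let $s=\lfloor c'\rho\rfloor$, where the constant $c'$ is so small that $100ds\le\kappa\rho$ and that $\delta>15ds$ on $\pi$. Proposition~\ref{p.steer} applies to $\pi$, and the walks that it provides avoid $P$. Let $x\notin\{b,b'\}$ be a vertex of one of them. If $x$ is within $15s$ of the middle part of $\pi$, then $\delta(x)>\kappa\rho$, so $x$ lies on no member of $\cA$ or $\cA'$. If $x$ is within $15s$ of the segment leaving $b$, then $\langle x-b,e\rangle>0$, so $x$ lies on no member of $\cA$; and it is too far away to lie on a member of $\cA'$. The other segment is treated in the same way.

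A member of $\cA$, followed by one of these walks and by the reversal of a member of $\cA'$, is therefore a link. The costs add to at most $C|\zeta|/\rho$. \qed

\subsection{Finding a balanced link}

\noindent{\bf Proof of Proposition~\ref{p.split}.} Take $\eps_0=1/(200d)$, and let $\rho_0$ be a large constant. For $x\in\Lambda$, set $\rho(x)=\eps\delta(x)$. Since $\delta(x)\le d\diam P$, we have
\begin{equation}\label{e.rho}
\rho(x)\le d\eps R\le r\qquad\text{and}\qquad\diam P\ge200\rho(x).
\end{equation}
Define $\tau(x)\in P$ as follows.
\begin{itemize}
\item If $\rho(x)<\rho_0$, let $\tau(x)$ be a vertex of $P$ nearest to $x$ in the graph distance of $\Z^d$.
\item If $\rho(x)\ge\rho_0$, follow a monotone path from $x$ to a vertex of $P$ at Euclidean distance $\delta(x)$. Stop at the first point $y(x)$ where $\delta\le\rho(x)$, and let $\tau(x)=u(y(x))$. The path from $x$ to $y(x)$ lies in $\Lambda$, has length at most $d\rho(x)/\eps$, and satisfies $\delta>\rho(x)-1$.
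\end{itemize}
Lemma~\ref{l.winding} provides neighbours $x,x'\in\Lambda$ with $d_P(\tau(x),\tau(x'))\ge|P|/4$. Label them so that $\rho:=\rho(x)\ge\rho(x')$, and note that $\rho(x')\ge\rho-1$.

{\em Case 1: $\rho(x')<\rho_0$.} Here $\rho<\rho_0+1$. The point $x$ is joined to $\tau(x)$ by a path of length at most $C/\eps$ that meets $P$ only at its last vertex and lies within $C\eps R$ of $\Lambda$. If $\rho(x)<\rho_0$, take a geodesic. Otherwise take the path to $y(x)$, followed by the reversals of $\sigma$ and of any member of $\cA$. The same is true of $x'$. Join the two paths by the edge $\{x,x'\}$ and erase loops. We obtain one link from $\tau(x)$ to $\tau(x')$ of length at most $C/\eps$. By itself, it is a family of cost $C'/\eps$ at scale $r$.

{\em Case 2: $\rho(x')\ge\rho_0$.} The points $y=y(x)$ and $y'=y(x')$ may be too close together for Lemma~\ref{l.link}, so we find a third point far from both.

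Start at a vertex of $P$ at Euclidean distance $\delta(x)$ from $x$, and follow $P$ until the distance from that vertex is $\lceil50\rho\rceil$. This is possible by~\eqref{e.rho}. Along this arc, some coordinate, say the $j$th, takes more than $50\rho$ values. At most $40\rho+2$ integers are within $10\rho$ of $y_j$ or $y'_j$. So the arc has a vertex $v$ with
$$|v_j-y_j|>10\rho\qquad\text{and}\qquad|v_j-y'_j|>10\rho .$$
Fix $i\ne j$. By the same count, there is an integer $t\in[0,50\rho]$ such that $x_i+t$ differs by more than $10\rho$ from both $y_i$ and $y'_i$.

Consider the path with three legs that runs straight from $x$ to $x+te_i$, then parallel to $e_j$ until its $j$th coordinate is $v_j$, and then monotonically to $v$. It has length at most $C\rho/\eps$ and stays within $50\rho$ of $\Lambda$. Stop it at the first point $y''$ where $\delta\le\rho$. On the first leg, $\delta\ge\rho/\eps-50\rho>\rho$, so $y''$ lies on the second or third leg. The $i$th coordinate is constant on the second leg and the $j$th on the third. In either case, $y''$ is at distance more than $10\rho$ from both $y$ and $y'$.

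Each of $y$ and $y'$ is joined to $y''$, by way of $x$, by a path of length at most $C\rho/\eps$ that stays within $50\rho$ of $\Lambda$ and on which $\delta>\rho-2\ge0.9\rho$. By Lemma~\ref{l.link} and~\eqref{e.rho}, the vertex $u(y'')$ is joined to each of $\tau(x)$ and $\tau(x')$ by a family of links of cost $C/\eps$ at scale $r$, lying within $C\eps R$ of $\Lambda$. By the triangle inequality, one of $\tau(x)$ and $\tau(x')$ is at $d_P$-distance at least $|P|/8$ from $u(y'')$. \qed

\section{The number of walks, via escape along a random ray}\label{s.walks}

To prove Theorem~\ref{t.walks}, we extend a walk at both ends by bridges that seldom meet it.

\begin{lemma}\label{l.escape}
Let $\ga$ be a walk of length $n\ge2$ with an endpoint at $0$, and let $H$ be the power of two in $[n,2n)$. There is a family of bridges of height $H$ that start at $0$ and lie in $[-3H,3H]^d$, of weight at least $\exp(-Cn^{1/d}\log n)$, each of which shares at most $Cn^{1/d}$ vertices with $\ga$.
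\end{lemma}

\noindent{\bf Proof of Theorem~\ref{t.walks}.} At least half of the walks $\ga$ of length $n$ satisfy $h(\ga_0)\le h(\ga_n)$. Given such a walk, use Lemma~\ref{l.escape} to attach a bridge rising from $\ga_n$, and its reflected version to attach one descending from $\ga_0$. These two are disjoint. We obtain a path $\omega$ of length at most $N=n^C$ that starts at its lowest height, ends at its highest, and returns to a previously visited vertex at most $k=\lceil Cn^{1/d}\rceil$ times. Each $\omega$ arises in at most $N$ ways. The family $\Omega$ of these paths therefore satisfies
\begin{equation}\label{e.omega}
w(\Omega)\ge(2N)^{-1}c_n\mu^{-n}\exp(-Cn^{1/d}\log n).
\end{equation}

Erase the loops of $\omega$ in the order in which they are completed. Each erasure lowers the number of returns, so there are at most $k$ erasures, and what is left is a weak bridge. Each erased loop is a rooted oriented polygon or an edge traversed twice. The path $\omega$ is determined by the weak bridge, the list of loops, and the times at which they are to be reinserted.

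By Lemma~\ref{l.classic}, the weak bridges of length at most $N$ have weight at most $CN$, and the possible loops have weight at most $CN^2$. Hence
$$w(\Omega)\le CN\sum_{i=0}^k(CN^3)^i\le\exp(C'n^{1/d}\log n).$$
Comparison with~\eqref{e.omega} proves the theorem. \qed

\medskip

\noindent{\bf Proof of Lemma~\ref{l.escape}.} Let $\xi$ be uniformly distributed on $[0,1]^{d-1}$. For integers $a\in[0,H]$, set $z(a)=(a,\lfloor a\xi\rfloor)$, where the integer part is taken in each coordinate. Note that $\sn{z(a')-z(a)}=a'-a$ for $a<a'$.

Consider the dyadic intervals $[i2^j,(i+1)2^j]\subseteq[0,H]$, where $i,j\in\N$. Call such an interval \emph{obstructed} if $z(i2^j)$ is within distance $2^{j+1}$ of $\ga$. We claim that the expected number of obstructed intervals is at most $Cn^{1/d}$.

Fix $j$. Since $\ga$ is a union of at most $H2^{-j}$ subwalks of length at most $2^j$, the points within $2^{j+1}$ of $\ga$ are covered by at most $CH2^{-j}$ cells of the form $2^j(v+[0,1)^d)$, with $v\in\Z^d$. Such a cell can contain $z(i2^j)$ only if $i=v_1$, and for $i\ge1$ it does so with probability at most $i^{1-d}$. Let $I=\lceil(H2^{-j})^{1/d}\rceil$. Treating $i<I$ and $i\ge I$ separately, we see that the expected number of obstructed intervals of length $2^j$ is at most
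$$I+CH2^{-j}I^{1-d}\le C'(H2^{-j})^{1/d}.$$
Summing over $j$ proves the claim.

Fix $\xi$ for which at most $Cn^{1/d}$ intervals are obstructed. Starting from $[0,H]$, repeatedly bisect any obstructed interval of length greater than one. This divides $[0,H]$ into at most $1+Cn^{1/d}$ intervals, each of which is unobstructed or has length one. For each such interval $[a,a']$, take the bridges from $z(a)$ to $z(a')$ provided by Theorem~\ref{t.point}. They have weight at least $(2H)^{-C}$ and lie within $2(a'-a)$ of $z(a)$. They avoid $\ga$ if the interval is unobstructed, and otherwise have at most $5^d$ vertices. Their concatenations form the required family. \qed

\end{document}
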